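\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\iid}{i.i.d.}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\KL}{KL}

\title{Finite expected coding volume forces spatial mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which finite-range Gibbs measures on $\Z^d$ are finitary factors of an \iid\ process with finite expected coding volume. They are exactly those satisfying exponential weak spatial mixing. Moreover, the existence of one coding whose radius has tails $O(r^{-a})$ for some $a>d-1$ implies the existence of another with exponential tails, produced by coupling-from-the-past for a probabilistic cellular automaton. No monotonicity is assumed. The results hold for all models without hard constraints, for the hard-core model, and for proper colorings with at least $2d+1$ colors.
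\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

Fix $d\ge2$ and a finite set $S$, and let $\mu$ be a probability measure on $S^{\Z^d}$. A \emph{coding} of $\mu$ is a measurable map $\varphi$, commuting with translations, which sends some \iid\ process $Y=(Y_v)_{v\in\Z^d}$ to a random field $X=\varphi(Y)$ with law $\mu$. The variables $Y_v$ may take values in any measurable space. The \emph{coding radius} $R_v$ at $v$ is the least $r\ge0$ for which the values of $Y$ within distance $r$ of $v$ almost surely determine $X_v$. Thus, up to null sets, the event $\{R_v\le r\}$ depends only on these values, and on this event so does $X_v$. We write $R:=R_\zero$ and call $R^d$ the \emph{coding volume}.

If $R<\infty$ almost surely, the coding is \emph{finitary} and $\mu$ is said to be \emph{ffiid}. If $Y_v$ also takes only finitely many values, $\mu$ is \emph{fv-ffiid}. The coding has \emph{exponential tails} if $\Pr(R>r)\le Ce^{-cr}$, and \emph{stretched-exponential tails} if $\Pr(R>r)\le Ce^{-r^c}$, for some $C,c>0$ and all $r$.

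Van den Berg and Steif~\cite{BS} asked whether the sub-critical Ising model is fv-ffiid with finite expected coding volume, and Spinka~\cite{S1} proved that it is. That proof, like the other known constructions, starts from a mixing property of the model and ends with a coding. Here we go in the opposite direction, and ask what the existence of such a coding says about an arbitrary model.

An \emph{interaction} is a family of weights $w_F\colon S^F\to[0,\infty)$, indexed by a finite collection $\cF$ of finite non-empty subsets of $\Z^d$, no two of which are translates. A \emph{term} is a translate $e$ of some $F\in\cF$, and $w_e$ denotes the translated weight. The interaction is \emph{fillable} if, however one chooses a configuration $\eta^e\in S^{e\setminus\{\zero\}}$ for each term $e\ni\zero$, there is an $s\in S$ such that $w_e(\eta^e,s)>0$ for all these terms. This is a finite-range form of the single-site fillability of~\cite{MP}. It holds when all weights are positive, and so covers every translation-invariant Markov random field with full support. It also holds for the hard-core and Widom--Rowlinson models and for proper $q$-colorings with $q\ge2d+1$.

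For finite $\Lambda\subset\Z^d$ and $\tau\in S^{\Z^d}$, let $\mu^\tau_\Lambda$ be the probability measure on configurations equal to $\tau$ off $\Lambda$ which is proportional to
\[ W_\Lambda(\sigma):=\prod_{e:\,e\cap\Lambda\ne\emptyset}w_e(\sigma_e). \]
For a fillable interaction this is well defined for every $\tau$ (see Section~\ref{sec:energy}). A \emph{Gibbs measure} is a probability measure on $S^{\Z^d}$ having these conditional distributions. The interaction satisfies \emph{exponential weak spatial mixing} if there are $C,c>0$ such that
\begin{equation}\label{eq:wsm}
\|\mu_\Lambda^\tau-\mu_\Lambda^{\tau'}\|_\Delta\le C|\Delta|\,e^{-c\dist(\Delta,\Lambda^c)}\qquad\text{for all finite }\Delta\subset\Lambda\text{ and all }\tau,\tau',
\end{equation}
where $\|\cdot\|_\Delta$ is the total variation distance between the marginals on $\Delta$.

\begin{theorem}\label{thm:mixing}
Let $\mu$ be a Gibbs measure for a fillable interaction. Suppose that $\mu$ has a coding with finite expected coding volume or, more generally, with $\Pr(R>r)=O(r^{-a})$ for some $a>d-1$. Then the interaction satisfies exponential weak spatial mixing. In particular, $\mu$ has exponential decay of correlations, and there is no other Gibbs measure, translation-invariant or not.
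\end{theorem}

The hypothesis concerns a single infinite-volume measure and allows polynomial errors. The conclusion is exponential and holds for every boundary condition, including those which $\mu$ almost never produces.

Our second result turns this into a characterization. As in~\cite{S1}, a \emph{probabilistic cellular automaton} (PCA) is a discrete-time evolution on $S^{\Z^d}$ driven by finite-valued \iid\ noise variables indexed by space and time. The new value at $v$ is a fixed function of the old values and the current noise in a bounded neighborhood of $v$. The PCA is \emph{exponentially uniformly ergodic} if it has the same limiting distribution from every initial state, and the least $i$ for which the value at the origin at time $0$ does not depend on the state at time $-i$ has exponential tails.

\begin{theorem}\label{thm:equiv}
Let $\mu$ be a Gibbs measure for a fillable interaction. The following are equivalent.
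\begin{enumerate}[\quad(a)]
\item $\mu$ is ffiid with finite expected coding volume.
\item $\mu$ is ffiid with $\Pr(R>r)=O(r^{-a})$ for some $a>d-1$.
\item The interaction satisfies exponential weak spatial mixing.
\item $\mu$ is the limiting distribution of an exponentially uniformly ergodic PCA.
\item $\mu$ is ffiid with exponential tails.
\item $\mu$ is fv-ffiid with stretched-exponential tails.
\end{enumerate}
\end{theorem}

\begin{remark}
There is thus a gap in the best achievable tails. Either $\mu$ has a coding with exponential tails, or every coding of $\mu$ has $\E R^a=\infty$ for all $a>d-1$.
\end{remark}

\begin{remark}
The general theorem of~\cite{S1} is that (d) implies (f). Theorem~\ref{thm:equiv} gives its converse for Gibbs measures: if any method yields finite expected coding volume, then so does coupling-from-the-past~\cite{PW}. The two requirements in the question of van den Berg and Steif also separate, since (a) implies (f) and a finite-valued source therefore comes at no further cost.
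\end{remark}

\begin{remark}
Theorem~\ref{thm:mixing} needs some restriction on hard constraints. Take $S=\{0,1,2\}$ and give an edge weight $0$ if exactly one of its endpoints has value $2$, and weight $1$ otherwise. The uniform \iid\ measure on $\{0,1\}^{\Z^d}$ is a Gibbs measure, and so is the point mass at the constant configuration $2$.
\end{remark}

Our last result says that finite expected coding volume is stable. Since $\cF$ may contain sets on which the weight is identically $1$, it allows arbitrary small finite-range perturbations.

\begin{theorem}\label{thm:open}
For each $\cF$, the fillable interactions having a Gibbs measure which is ffiid with finite expected coding volume form an open subset of $\prod_{F\in\cF}[0,\infty)^{S^F}$.
\end{theorem}

\smallskip\noindent
{\bf Background.}
Sufficient conditions for a finitary coding with good tails have been found for the Ising model~\cite{BS}, for high-noise fields~\cite{HS} and for monotone models~\cite{HaS}. For general Markov random fields, Spinka~\cite{S2} obtained exponential tails from strong spatial mixing, and power-law tails from weak spatial mixing. In two dimensions the latter improves to exponential tails by~\cite{MOS}. Finite-valued sources are treated in~\cite{S1,MS}.

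Much less is known about necessary conditions. Using ideas of Marton and Shields~\cite{MaS}, van den Berg and Steif~\cite{BS} showed that, in the absence of hard constraints, a second \emph{translation-invariant} Gibbs measure rules out a finitary coding; see~\cite{S2} for an extension. The same paper contains a result obtained with Peres, that the critical Ising model has no coding with finite expected volume, because such a coding would make correlations summable. More recently, Chazottes, Gallo and Takahashi~\cite{CGT} derived Gaussian concentration from a finite second moment of the coding volume. For ferromagnets, Simon's inequality~\cite{Simon} turns correlations of order $o(r^{-(d-1)})$ into exponentially small ones. Theorem~\ref{thm:mixing} may be seen as a counterpart for general interactions, with the tail of the coding radius in place of the two-point function. To our knowledge, no earlier result derives exponential decay of correlations, or excludes non-invariant Gibbs measures, from the existence of a coding for a general interaction.

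\smallskip\noindent
{\bf Notation.}
Distances are measured in the $\ell_\infty$-norm. Using the $\ell_1$-norm instead changes coding radii by a factor of at most $d$. Intervals consist of integers. We fix a fillable interaction and an integer $\rho\ge1$ bounding the diameter of its terms, and set
\[ A^{+r}:=\{v:\dist(v,A)\le r\},\qquad \partial A:=A^{+\rho}\setminus A. \]
Thus $\mu_\Lambda^\tau$, restricted to $\Lambda$, depends on $\tau$ only through $\tau_{\partial\Lambda}$. Relative entropy is denoted by $\KL(\cdot\,\|\,\cdot)$.

\smallskip\noindent
{\bf Organization.}
Section~\ref{sec:finite-size} introduces a finite-size condition, states two propositions about it, and deduces the theorems. The first proposition, which extracts mixing from a coding, is the main step and is proved in Section~\ref{sec:entropy}. Section~\ref{sec:block} constructs a block update, which Section~\ref{sec:pca} uses to prove the second. Section~\ref{sec:open} lists open questions.

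\section{A finite-size condition and proof of the theorems}\label{sec:finite-size}

Define
\[ \theta(L,\ell):=\sup\big\{\|\mu_\Lambda^\tau-\mu_\Lambda^{\tau'}\|_\Delta:\ \Lambda\text{ finite},\ \diam\Delta\le L,\ \dist(\Delta,\Lambda^c)\ge\ell,\ \tau,\tau'\in S^{\Z^d}\big\}. \]
It matters that $\Delta$ and $\Lambda$ may have any shape, and not only that of a box.

The first proposition needs neither equivariance nor identically distributed inputs. The radii $R_v$ are defined in this generality just as before.

\begin{proposition}\label{prop:A}
Let $X$ be a measurable function of independent random variables $(Y_v)_{v\in\Z^d}$, and suppose that its law $\mu$ is a Gibbs measure. If $\sup_v\Pr(R_v>r)=O(r^{-a})$ for some $a>d-1$, then $\theta(K\ell,\ell)\to0$ as $\ell\to\infty$ for every integer $K\ge1$.
\end{proposition}

The second shows that it is enough for $\theta$ to be small at one scale. Criteria of this type go back to Dobrushin and Shlosman~\cite{DS}. The one below asks for no control near the boundary.

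\begin{proposition}\label{prop:B}
There is $\epsilon_d>0$, depending only on $d$, with the following property. If
\begin{equation}\label{eq:fs}
\theta\big(50(d+1)\ell,\ \ell\big)<\epsilon_d\qquad\text{for some integer }\ell\ge\rho,
\end{equation}
then the interaction satisfies exponential weak spatial mixing, and its unique Gibbs measure is the limiting distribution of an exponentially uniformly ergodic PCA.
\end{proposition}

We also use the following result, which combines the two general theorems in~\cite[Section~2]{S1}.

\begin{theorem}[Spinka~\cite{S1}]\label{thm:spinka}
If $\mu$ is the limiting distribution of an exponentially uniformly ergodic PCA, then $\mu$ is both ffiid with exponential tails and fv-ffiid with stretched-exponential tails.
\end{theorem}

\subsection{Proof of Theorems~\ref{thm:mixing} and~\ref{thm:equiv}}
By Markov's inequality, (a) implies (b) with $a=d$. By Proposition~\ref{prop:A}, (b) implies~\eqref{eq:fs}. Condition (c) also implies~\eqref{eq:fs}, since it gives $\theta(L,\ell)\le C(L+1)^de^{-c\ell}$. By Proposition~\ref{prop:B}, \eqref{eq:fs} implies (c) and (d). By Theorem~\ref{thm:spinka}, (d) implies (e) and (f), and each of these implies (a). This proves Theorem~\ref{thm:equiv}. Theorem~\ref{thm:mixing} follows, as uniqueness and exponential decay of correlations are immediate from~\eqref{eq:wsm}. \qed

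\subsection{Proof of Theorem~\ref{thm:open}}
We have just seen that the set in question consists of the fillable interactions satisfying~\eqref{eq:fs}. Fillability is an open condition, since positive weights remain positive under small perturbations. If $\Lambda'\subset\Lambda$, then $\mu^\tau_\Lambda$ is a mixture of measures $\mu^\xi_{\Lambda'}$. So in the definition of $\theta(L,\ell)$ we may take $\Lambda=\Delta^{+(\ell-1)}$. Up to translation this leaves finitely many cases, and hence $\theta(L,\ell)$ is a continuous function of the fillable interaction. \qed

\subsection{Changing the boundary condition}\label{sec:energy}
To \emph{refill} a site is to change its value so that all terms containing it have positive weight. If several sites are refilled one after another, then at the end every term containing one of them has positive weight. Refilling all sites of $\Lambda$ shows that $\mu_\Lambda^\tau$ is well defined. By compactness, at least one Gibbs measure exists.

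\begin{lemma}\label{lem:energy}
There is a constant $C_0$, depending only on the interaction, such that if $\dist(\Delta,\Lambda^c)>\rho$ and $\tau,\tau'$ differ at $k$ sites of $\partial\Lambda$, then
\[ \mu_\Lambda^\tau(\sigma_\Delta=\eta)\le e^{C_0k}\,\mu_\Lambda^{\tau'}(\sigma_\Delta=\eta)\qquad\text{for all }\eta\in S^\Delta. \]
\end{lemma}

\begin{proof}
We may assume that $\tau$ and $\tau'$ differ only at $u\in\partial\Lambda$. Take $\sigma$ with boundary condition $\tau$ and positive weight. Change its value at $u$ to $\tau'_u$, and then refill the sites of $\Lambda$ within distance $\rho$ of $u$. The resulting $\sigma'$ has positive weight and agrees with $\sigma$ on $\Delta$. Boundedly many factors have changed, so $W_\Lambda(\sigma)\le CW_\Lambda(\sigma')$, and each $\sigma'$ has boundedly many preimages. Hence the total weight of $\{\sigma_\Delta=\eta\}$ under $\tau$ is at most a constant times its total weight under $\tau'$. Exchanging $\tau$ and $\tau'$ and summing over $\eta$ compares the normalizing constants.
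\end{proof}

\section{From a coding to mixing -- proof of Proposition~\ref{prop:A}}\label{sec:entropy}

We begin with the idea. A boundary condition tilts $\mu$, and we lift this tilt to the independent inputs. Its entropy must then be shared among disjoint shells of inputs, so one shell receives only a small part. On the other hand, by the Markov property, all influence on the interior passes through the spins in the middle of that shell. These spins are functions of the inputs in the shell, except at sites with a large coding radius, and by Lemma~\ref{lem:energy} each such site transmits a bounded amount of entropy.

The difficulty is that the tilt may create many such sites. They are strongly dependent, and in an arbitrary coding one unlikely event could produce a great number of them. The first lemma rules this out, by using that a site whose radius exceeds $r$ is also exceptional at every smaller scale.

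Set $\gamma:=(a-d+1)/2>0$ and
\[ N_r(A):=|\{v\in A:R_v>r\}|, \]
which is a function of $Y_{A^{+r}}$. A \emph{plate of side $n$} is a translate of $[0,n)^{d-1}\times\{0\}$, up to a permutation of the coordinates.

\begin{lemma}\label{lem:moment}
For every $\epsilon>0$ there are an integer $b\ge2$ and constants $c,C>0$ such that, for every sufficiently large power $r$ of $b$ and every plate $\Gamma$ of side $n\ge r$,
\[ \log\E\exp\big(cr^{-\epsilon}N_r(\Gamma)\big)\le C(n/r)^{d-1}r^{-\gamma}. \]
\end{lemma}

To state the second lemma, fix $K$, let $\ell$ be large and put $n:=\lfloor\ell/3\rfloor$. Take $\Delta,\Lambda,\tau$ as in the definition of $\theta(K\ell,\ell)$ and write $\pi:=\mu_\Lambda^\tau$. Let $V_0$ be the union of the cubes $nz+[0,n)^d$, $z\in\Z^d$, that meet $\Delta$. There are at most $M:=(4K+1)^d$ of them. Let $V_t:=V_0^{+t}$, so that $V_{n+\rho}\subset\Lambda$, and define the non-decreasing function
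\[ h(t):=\KL\big(\pi|_{V_t}\,\big\|\,\mu|_{V_t}\big),\qquad 0\le t\le n. \]
In this section, constants do not depend on $\ell,\Delta,\Lambda$ or $\tau$. Both $\pi$ and $\mu$ are mixtures of measures $\mu^\xi_{V_{n+\rho}}$, so Lemma~\ref{lem:energy} gives
\begin{equation}\label{eq:start}
h(n)\le C_0|\partial V_{n+\rho}|\le Cn^d.
\end{equation}

\begin{lemma}\label{lem:contract}
Let $r\ge\rho$, let $0\le t'<t\le n$ with $t-t'\ge3r$, and let $0<\lambda\le1$. Then
\[ h(t')\le\frac C\lambda\Big(\frac r{t-t'}\,h(t)+\max_{t'\le u\le t}\log\E e^{\lambda N_r(\partial V_u)}\Big). \]
\end{lemma}

We first deduce the proposition, and then prove the two lemmas.

\subsection{Proof of Proposition~\ref{prop:A}}
Choose $0<\alpha\le\frac12$ with $\alpha(d-1)\le\gamma/4$, and set
\[ \kappa:=\tfrac12\min\{\alpha,\gamma/4\},\qquad J:=\lceil d/\kappa\rceil+1. \]
Apply Lemma~\ref{lem:moment} with $\epsilon=\kappa$, and let $r$ be the largest power of $b$ not exceeding $n^{1-\alpha}$. Then $r/n\le n^{-\alpha}$ and $(n/r)^{d-1}r^{-\gamma}\le Cn^{-\gamma/4}$.

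For $u\le n$, the set $V_u$ is a union of at most $M$ cubes of side at most $3n$. Hence $\partial V_u$ is covered by $M':=2d\rho M$ plates of side $4n$. With $\lambda:=cr^{-\kappa}/M'$, H\"older's inequality and Lemma~\ref{lem:moment} give
\[ \log\E e^{\lambda N_r(\partial V_u)}\le Cn^{-\gamma/4}. \]
Since $1/\lambda\le Cn^\kappa$, Lemma~\ref{lem:contract} shows that for large $n$, whenever $t-t'=\lfloor n/J\rfloor$,
\[ h(t')\le Cn^\kappa\big(n^{-\alpha}h(t)+n^{-\gamma/4}\big)\le Cn^{-\kappa}\big(h(t)+1\big). \]
Applying this $J$ times, starting from~\eqref{eq:start}, yields
\[ h(0)\le C\big(n^{d-\kappa J}+n^{-\kappa}\big)\le Cn^{-\kappa}. \]
As $\Delta\subset V_0$, Pinsker's inequality gives $\|\mu^\tau_\Lambda-\mu\|_\Delta\le Cn^{-\kappa/2}$. By the triangle inequality, $\theta(K\ell,\ell)\le C\ell^{-\kappa/2}$. \qed

\subsection{Proof of Lemma~\ref{lem:moment}}
Let $q:=3^{d-1}$, and let $\Phi_r(\lambda)\ge1$ be the supremum of $\E e^{\lambda N_r(\Gamma)}$ over all plates $\Gamma$ of side $r$. A plate $\Gamma$ of side $n\ge r$ is covered by a grid of $\lceil n/r\rceil^{d-1}$ plates of side $r$. Split these into $q$ classes according to their position in the grid modulo $3$. Plates in one class have disjoint $r$-neighborhoods, so their counts $N_r$ are independent. H\"older's inequality over the classes gives
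\begin{equation}\label{eq:holder}
\E e^{(\lambda/q)N_r(\Gamma)}\le\Phi_r(\lambda)^{\lceil n/r\rceil^{d-1}}.
\end{equation}

Choose $b$ with $b^\epsilon\ge2q$, and set $\lambda_r:=c_1r^{-\epsilon}$, with $c_1>0$ to be chosen. Then $2\lambda_{br}\le\lambda_r/q$. Let $\Gamma$ be a plate of side $br$. By a union bound, $\Pr(N_{br}(\Gamma)>0)\le C_1^2(br)^{-2\gamma}$ for some constant $C_1$. Since $N_{br}(\Gamma)\le N_r(\Gamma)$, the Cauchy--Schwarz inequality gives
\[ \E e^{\lambda_{br}N_{br}(\Gamma)}\le1+\Pr\big(N_{br}(\Gamma)>0\big)^{1/2}\big(\E e^{(\lambda_r/q)N_r(\Gamma)}\big)^{1/2}. \]
Together with~\eqref{eq:holder}, this yields
\begin{equation}\label{eq:recursion}
\Phi_{br}(\lambda_{br})\le1+C_1(br)^{-\gamma}\,\Phi_r(\lambda_r)^{b^{d-1}}.
\end{equation}
Take a power $r_0$ of $b$ with $C_1r_0^{-\gamma}2^{b^{d-1}}\le1$. As a plate of side $r_0$ has $r_0^{d-1}$ sites, we can choose $c_1$ so small that $\Phi_{r_0}(\lambda_{r_0})\le2$. By~\eqref{eq:recursion} and induction, $\Phi_r(\lambda_r)\le2$ for all powers $r\ge r_0$ of $b$. Using~\eqref{eq:recursion} once more, $\Phi_r(\lambda_r)\le1+Cr^{-\gamma}$ for all powers $r>r_0$. The lemma follows from~\eqref{eq:holder} with $c:=c_1/q$. \qed

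\subsection{Proof of Lemma~\ref{lem:contract}}
We use the entropy inequality
\begin{equation}\label{eq:DV}
\E_{\Q}f\le\KL(\Q\,\|\,\Pr)+\log\E_{\Pr}e^f .
\end{equation}
Let $\Pr$ be the law of $Y$, and let $\Q$ have density $\frac{d\pi|_{V_t}}{d\mu|_{V_t}}(X_{V_t})$ with respect to $\Pr$. Then $\KL(\Q\,\|\,\Pr)=h(t)$, and under $\Q$ the configuration $X_{V_t}$ has law $\pi|_{V_t}$. Write $\Pr_A$ and $\Q_A$ for the laws of $Y_A$ under the two measures.

\smallskip\noindent
{\bf Step 1: choosing a shell.}
Let $k:=\lfloor(t-t')/3r\rfloor$. For $1\le j\le k$, put $t_j:=t'+(3j-2)r$ and $A_j:=(\partial V_{t_j})^{+r}$. The distance from a site of $A_j$ to $V_0$ lies in $(t_j-r,t_j+2r]$, so these sets are disjoint. Since $\Pr$ is a product measure, \eqref{eq:DV} applied to $f=\sum_j\log(d\Q_{A_j}/d\Pr_{A_j})$ gives
\[ \sum_{j=1}^k\KL(\Q_{A_j}\,\|\,\Pr_{A_j})\le h(t). \]
Hence for some $j$, writing $V:=V_{t_j}$ and $A:=A_j$,
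\begin{equation}\label{eq:shell}
I:=\KL(\Q_A\,\|\,\Pr_A)\le\frac{h(t)}k\le\frac{6r}{t-t'}\,h(t).
\end{equation}
Note that $\dist(V_{t'},V^c)>\rho$ and $V\cup\partial V\subset V_t$.

\smallskip\noindent
{\bf Step 2: passing through the shell.}
For $\eta\in S^{V_{t'}}$, let $g(\eta):=\mu_V^X(\sigma_{V_{t'}}=\eta)$, a function of $X_{\partial V}$. Both $\pi$ and $\mu$ have the conditional distributions $\mu_V^\xi$ in $V$, so
\[ \pi|_{V_{t'}}(\eta)=\E_\Q\,g(\eta),\qquad\mu|_{V_{t'}}(\eta)=\E_\Pr\,g(\eta). \]
For $v\in\partial V$, let $\tilde X_v$ equal $X_v$ if $R_v\le r$, and some fixed element of $S$ otherwise. Define $\tilde g$ from $\tilde X$ as $g$ was defined from $X$, and let $N:=N_r(\partial V)$. Both $\tilde g$ and $N$ are functions of $Y_A$, and Lemma~\ref{lem:energy} gives $e^{-C_0N}\tilde g\le g\le e^{C_0N}\tilde g$. Therefore, $\Q$-almost surely,
\begin{equation}\label{eq:kernels}
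\E_\Q[g(\eta)\mid Y_A]\le e^{2C_0N}\,\E_\Pr[g(\eta)\mid Y_A]\qquad\text{for all }\eta.
\end{equation}
Consider two laws for a pair $(Y_A,\eta)$. In the first, $Y_A$ has law $\Q_A$ and $\eta$ has conditional law $\E_\Q[g(\cdot)\mid Y_A]$. The second is defined in the same way from $\Pr$. Their $\eta$-marginals are $\pi|_{V_{t'}}$ and $\mu|_{V_{t'}}$. By monotonicity of relative entropy under taking marginals, the chain rule and~\eqref{eq:kernels},
\[ h(t')\le I+2C_0\,\E_\Q N. \]

\smallskip\noindent
{\bf Step 3: counting the exceptional sites.}
As $N$ is a function of $Y_A$, we may apply~\eqref{eq:DV} to $\Q_A$ and $\Pr_A$, obtaining $\lambda\E_\Q N\le I+\log\E_\Pr e^{\lambda N}$. Combining this with Step~2 and~\eqref{eq:shell} completes the proof. \qed

\section{The block update}\label{sec:block}

Fix an integer $\ell\ge\rho$, and put $L:=50(d+1)\ell$ and $\theta:=\theta(L,\ell)$. We assume throughout that $\theta<1$. For an integer $m\ge2d+2$, let
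\[ B:=[-L,(m+1)L]^d,\qquad\cC:=[0,mL]^d,\qquad B^\circ:=[dL,(m-d)L]^d. \]
The aim of this section is the following lemma.

\begin{lemma}\label{lem:block}
Let $\delta>0$ and suppose that $(1-\theta)^{-4(2m+1)^d}\le1+\delta$. Then there are a finite-valued random variable $\omega$, which is ``good'' with probability at least $1-\delta$, and maps $\Psi_\omega\colon S^{\Z^d}\to S^{\Z^d}$ with the following properties.
\begin{enumerate}[\quad(i)]
\item $\Psi_\omega(x)$ equals $x$ off $B$, and on $B$ it depends only on $x_{B\cup\partial B}$.
\item For every $\tau$, if $x$ has law $\mu_B^\tau$ and is independent of $\omega$, then $\Psi_\omega(x)$ has law $\mu_B^\tau$.
\item If $\omega$ is good, then $\Psi_\omega(x)_v$ depends only on the values of $x$ within distance $dL$ of $v$, and for $v\in B^\circ$ it does not depend on $x$ at all.
\end{enumerate}
\end{lemma}

\subsection{Informal description}
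The usual update resamples all of $B$ given its boundary, and this is what is done under strong spatial mixing in~\cite{S2}. Under weak mixing it may not be local, since one boundary spin can be felt along the entire boundary of $B$.

Instead, we cut $\cC$ into cells of side $L$ and paste an independent fresh sample into each cell. This leaves a defect along the faces of the cells. We cover the middle of each face by another fresh sample, which we join to the two adjacent cells by a local resampling. The defect now lies along the faces of codimension two. We continue in this way until the vertices are covered and no defect is left. Every resampling takes place far from the existing defects, which is why weak mixing suffices. The law of the result is very nearly the correct one, and a correction of small probability makes it exact.

Exchanging two samples on a region is familiar from disagreement percolation~\cite{Berg}. Working through the faces in order of codimension is the handle induction of geometric topology; see~\cite{Hastings} for a use of related ideas in lattice systems. The next lemma is a form of ratio weak mixing, in the spirit of~\cite{Alexander}.

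\subsection{Pasting one sample}

\begin{lemma}\label{lem:ratio}
Let $D$ be a non-empty set with $\diam D^{+2\ell}\le L$, and let $U:=D^{+3\ell}$. For $\xi\in S^{\partial U}$ and $\eta\in S^D$, let $Z(\xi,\eta)$ be the sum of $W_{U\setminus D}$ over configurations on $U\setminus D$ with these boundary values. Then for all $\xi,\xi',\eta,\eta'$,
\[ (1-\theta)^2Z(\xi,\eta)Z(\xi',\eta')\le Z(\xi,\eta')Z(\xi',\eta). \]
\end{lemma}

\begin{proof}
Let $\Sigma:=\{v:\ell\le\dist(v,D)<\ell+\rho\}$, and let $p_{\xi,\eta}$ be the marginal on $\Sigma$ of $\mu^{\xi,\eta}_{U\setminus D}$. The set $\Sigma$ has diameter at most $L$ and is at distance at least $\ell$ from the complement of $U\setminus D$. So any two of these marginals are within $\theta$ in total variation, and hence
\[ 1-\theta\le\sum_{\zeta\in S^\Sigma}\sqrt{p_{\xi,\eta}(\zeta)\,p_{\xi',\eta'}(\zeta)}\le1. \]
No term meets both sides of $\Sigma$, so $Z(\xi,\eta)p_{\xi,\eta}(\zeta)=f_\xi(\zeta)g_\eta(\zeta)$ for some non-negative functions $f_\xi$ and $g_\eta$. It follows that
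\[ \sqrt{Z(\xi,\eta)Z(\xi',\eta')}\ \sum_\zeta\sqrt{p_{\xi,\eta}(\zeta)\,p_{\xi',\eta'}(\zeta)} \]
is unchanged when $\eta$ and $\eta'$ are exchanged. The lemma follows.
\end{proof}

Fix $\tau$, and consider configurations equal to $\tau$ off $B$. Say that a probability measure $\pi$ on such configurations is \emph{Gibbs on} $G\subset B$ if $\pi(x)=W_G(x)F(x_{B\setminus G})$ for some function $F\ge0$. It is then Gibbs on every subset of $G$. The only measure which is Gibbs on $B$ is $\mu_B^\tau$.

Let $H$ be a set such that $H^{+5\ell}$ lies in $B$ and has diameter at most $L$. A term is \emph{crossing} if it meets both $H$ and $H^c$. Suppose that each crossing term has been declared either \emph{repaired} or \emph{abandoned}. Let $D_H$ be the union of the repaired terms, let $T_H$ be the union of the abandoned ones, and let $U_H:=D_H^{+3\ell}$. Note that $T_H$, $U_H$ and $\partial U_H$ all lie in $H^{+5\ell}$.

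\begin{lemma}\label{lem:paste}
There is a Markov kernel $\sK_H$ which changes a configuration only on $H\cup U_H$, drawing the new values from a law that depends only on the old values on $\partial U_H$, and which has the following property. For every $\tau$ and every $\pi$ which is Gibbs on a set $G\supset U_H$, there is a probability measure $\pi'$, Gibbs on $(G\cup H)\setminus T_H$, such that
\[ \pi\sK_H\le(1-\theta)^{-4}\pi'. \]
\end{lemma}

\begin{proof}
We drop the subscript $H$. Fix a reference configuration $o$. For a pair $(x,y)$ of configurations, let $(z,z')$ be the pair obtained by exchanging them on $H$. Thus $z$ equals $y$ on $H$ and $x$ off $H$. If $x\sim\pi$ and $y\sim\mu_B^o$ are independent, their joint law is proportional to
\[ \Omega(x,y):=F(x_{B\setminus G})\,W_G(x)\,W_B(y). \]
Define $\Omega'$ from this product by replacing $w_e(x)w_e(y)$ with $w_e(z)w_e(z')$ for each repaired term $e$. These factors are all present, since $D\subset U\subset G$.

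For a pair $\xi$ of configurations on $\partial U$, let $Z_\xi$ and $Z'_\xi$ be the sums, over $(x,y)$ on $U$, of the product of the factors of $\Omega$ and $\Omega'$ coming from terms that meet $U$. These factors do not involve $F$, $G$ or $\tau$. Both sums are positive. Indeed, in either product each variable $x_v$ or $y_v$ with $v\in U$ occurs in exactly one factor for each term containing $v$, so the variables can be refilled one at a time.

The kernel is as follows. Given $x$, sample $y\sim\mu_B^o$. Then resample $(x,y)$ on $U$ with probability proportional to the factors of $\Omega'$ just described, and output $z$. This has the required locality. Let $\pi'$ be the law of $z$ under the normalized $\Omega'$.

\smallskip\noindent
{\bf Step 1: $\pi'$ is Gibbs on $G':=(G\cup H)\setminus T$.}
A term $e$ meeting $G'$ is not abandoned, so there are three cases. If $e\subset H$, then $\Omega'$ has the factor $w_e(y)=w_e(z)$. If $e\cap H=\emptyset$, then $e$ meets $G$, and $\Omega'$ has the factor $w_e(x)=w_e(z)$. If $e$ is repaired, then $\Omega'$ has the factor $w_e(z)$. No other factor involves $z_{G'}$. Thus $\Omega'$ is $W_{G'}(z)$ times a function of $z_{B\setminus G'}$ and $z'$, and we sum over $z'$.

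\smallskip\noindent
{\bf Step 2: comparison with $\pi'$.}
If $D=\emptyset$, then $\Omega'=\Omega$ and $\pi\sK_H=\pi'$. Otherwise, every term meeting $U$ either meets $U\setminus D$ or is contained in $D$, and all repaired terms are of the second kind. Summing first over $U\setminus D$, we get
\[ Z_\xi=\sum_\eta c(\eta)\bar Z(\xi,\eta),\qquad Z'_\xi=\sum_\eta c'(\eta)\bar Z(\xi,\eta). \]
Here $\eta$ runs over pairs of configurations on $D$, the coefficients $c$ and $c'$ are non-negative, and $\bar Z$ is the product of two partition functions as in Lemma~\ref{lem:ratio}, one for $x$ and one for $y$. Applying that lemma to both, and summing over $\eta,\eta'$ with weights $c(\eta)c'(\eta')$, gives
\[ (1-\theta)^4Z_\xi Z'_{\xi'}\le Z_{\xi'}Z'_\xi\qquad\text{for all }\xi,\xi'. \]
The factors coming from terms that miss $U$ are the same in $\Omega$ and $\Omega'$. Hence the law of the pair after resampling has a density proportional to $Z_\xi/Z'_\xi$ with respect to the normalized $\Omega'$. This density has mean one, and any two of its values have ratio at most $(1-\theta)^{-4}$. So it is bounded by $(1-\theta)^{-4}$, and we pass to the law of $z$.
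\end{proof}

\subsection{Formal definition of the update}
For $v\in\Z^d$, let $u_i(v)$ be the distance from $v_i$ to $L\Z$. For $-1\le k\le d$, put $\beta_k:=20(k+1)\ell$ and define the \emph{defect set}
\[ E_k:=\big\{v\in\cC^{+\beta_k}:\ u_i(v)\le\beta_k\text{ for at least }k+1\text{ indices }i\big\}. \]
Thus $E_{-1}=\cC$ and $E_d=\emptyset$. For $0\le k\le d$, a \emph{$k$-handle} is a product of $d$ intervals, of which $k$ are \emph{short} and $d-k$ are \emph{long}, these being of the forms
\begin{align*}
\text{short:}\quad&[\,jL-(20k+5)\ell,\ jL+(20k+5)\ell\,],&&0\le j\le m,\\
\text{long:}\quad&[\,jL+(20k+16)\ell,\ (j+1)L-(20k+16)\ell\,],&&0\le j<m.
\end{align*}
There are $(2m+1)^d$ handles in all. A term crossing a handle is repaired if, in every long direction, all of its sites lie in the corresponding long interval. Otherwise it is abandoned.

\begin{lemma}\label{lem:geometry}
Let $0\le k\le d$.
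\begin{enumerate}
\item As $H$ runs over the $k$-handles, the sets $H^{+5\ell}$ are disjoint, lie in $B$, and have diameter at most $L$.
\item The $k$-handles cover $E_{k-1}\setminus E_k$.
\item For every $k$-handle $H$, we have $T_H\subset E_k$.
\item For every $k$-handle $H$, the set $U_H\cup\partial U_H$ is disjoint from $E_{k-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Distinct intervals in the above list are at distance at least $11\ell$. The other claims follow from $L=50(d+1)\ell$.

(2) A site of $E_{k-1}\setminus E_k$ has $u_i\le20k\ell$ in exactly $k$ directions, and $u_i>(20k+20)\ell$ in the others. As it belongs to $\cC^{+20k\ell}$, these coordinates lie in short and long intervals, respectively.

(3) Terms have diameter at most $\ell$. So every site of an abandoned term has $u_i\le(20k+6)\ell$ in the $k$ short directions, and $u_i\le(20k+17)\ell$ in some long direction. It also lies in $H^{+\ell}\subset\cC^{+\beta_k}$.

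(4) A repaired term leaves $H$ in a short direction. So each of its sites has $u_i>(20k+4)\ell$ in that direction and in all $d-k$ long directions. A site of $U_H\cup\partial U_H$ is within $4\ell$ of such a site, and therefore has $u_i\le20k\ell$ in at most $k-1$ directions.
\end{proof}

Let $\sK$ be the kernel which applies $\sK_H$ for all $0$-handles, then for all $1$-handles, and so on up to the $d$-handles. We refer to these as stages $0,\dots,d$. We realize each $\sK_H$ by an independent random function from $S^{\partial U_H}$ to $S^{H\cup U_H}$, so that $\sK$ becomes a random map with finitely many possible values.

\subsection{Proof of Lemma~\ref{lem:block}}
Start from $\mu_B^\tau$, which is Gibbs on $B\setminus E_{-1}$. Suppose that before stage $k$ the law is bounded by a multiple of a measure which is Gibbs on $G=B\setminus E_{k-1}$. Apply Lemma~\ref{lem:paste} to the $k$-handles in turn, each time replacing $G$ by $(G\cup H)\setminus T_H$. The hypothesis $U_H\subset G$ holds each time by parts (1) and (4) of Lemma~\ref{lem:geometry}. By parts (2) and (3), the final $G$ contains $B\setminus E_k$. After stage $d$ the bounding measure is Gibbs on $B$, and so
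\[ \mu_B^\tau\sK\le(1-\theta)^{-4(2m+1)^d}\mu_B^\tau\le(1+\delta)\mu_B^\tau. \]
Therefore
\[ \nu^\tau:=\delta^{-1}\big((1+\delta)\mu_B^\tau-\mu_B^\tau\sK\big) \]
is a probability measure, whose restriction to $B$ depends only on $\tau_{\partial B}$. With probability $1/(1+\delta)$, declare $\omega$ good and let $\Psi_\omega$ be the random map $\sK$. Otherwise, let $\Psi_\omega$ replace $x_B$ by a sample from $\nu^x$, again realized by a random function of $x_{\partial B}$. Properties (i) and (ii) hold by construction.

For (iii), stage $0$ reads no old values, and each later stage has range at most $L$ by Lemma~\ref{lem:geometry}(1). This gives the range $dL$. It remains to check that, after stage $k$, the values on $[kL,(m-k)L]^d\setminus E_k$ do not depend on $x$. For $k=0$ these sites lie in $0$-handles, so this is clear. Let $k\ge1$ and let $v$ be such a site. If $v\in H\cup U_H$ for a $k$-handle $H$, its new value is a function of $\omega$ and of the values on $\partial U_H$ before the stage. The sites of $\partial U_H$ are within distance $L$ of $v$ and outside $E_{k-1}$, so the induction hypothesis applies to them. Otherwise $v$ is not changed, and $v\notin E_{k-1}$ by Lemma~\ref{lem:geometry}(2), so the induction hypothesis applies to $v$ itself. The case $k=d$ is the required statement. \qed

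\section{Proof of Proposition~\ref{prop:B}}\label{sec:pca}

Choose $m\ge2d+2$, depending only on $d$, such that
\begin{equation}\label{eq:m}
(2d+1)^d\big((m+3)^d-(m-2d-1)^d\big)-(m-2d-1)^d\le-2.
\end{equation}
This is possible because the first term is $O(m^{d-1})$. Let $\delta:=(m+5)^{-2d}$, and define $\epsilon_d\in(0,1)$ by $(1-\epsilon_d)^{-4(2m+1)^d}=1+\delta$. If~\eqref{eq:fs} holds, then Lemma~\ref{lem:block} applies.

\subsection{The automaton}
At each time, every site $u$ tosses a fair coin and draws an independent copy $\omega_u$ of $\omega$. It \emph{fires} if its coin is the only one showing heads within distance $(m+5)L$. Let $p>0$ be the probability of this event. Each firing site $u$ applies the translate of $\Psi_{\omega_u}$ to the block $u+B$. The blocks of distinct firing sites are more than $3L$ apart, so this defines a PCA.

By properties (i) and (ii), every Gibbs measure is stationary for this PCA. For the same reason, if we suppress all firings with $u+B\not\subset\Lambda$, then the resulting chain preserves $\mu_\Lambda^\tau$ for every $\tau$.

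\subsection{Coalescence}
Call the sets $Lz+[0,L)^d$, $z\in\Z^d$, \emph{tiles}. In a given time step, a tile $Q$ meets at most one firing block $u+B$. Define a set $\cT(Q)$ of tiles as follows.
\begin{itemize}
\item If $Q$ meets no firing block, then $\cT(Q):=\{Q\}$.
\item If $\omega_u$ is good and $Q\subset u+B^\circ$, then $\cT(Q):=\emptyset$.
\item If $\omega_u$ is good and $Q\not\subset u+B^\circ$, then $\cT(Q)$ consists of the $(2d+1)^d$ tiles in $Q^{+dL}$.
\item If $\omega_u$ is not good, then $\cT(Q)$ consists of the tiles meeting $(u+B)^{+\rho}$. There are at most $(m+5)^d$ of these.
\end{itemize}
By Lemma~\ref{lem:block}, the new values on $Q$ are determined by the noise and the old values on the tiles in $\cT(Q)$. All sites of these tiles are within distance $(m+5)L$ of $Q$.

There are $(m+3)^dL^d$ sites $u$ for which $u+B$ meets $Q$, and at least $(m-2d-1)^dL^d$ of them satisfy $Q\subset u+B^\circ$. The events that they fire are disjoint, and each has probability $p$. By~\eqref{eq:m} and the choice of $\delta$,
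\[ \E|\cT(Q)|\le1+pL^d\big(-2+\delta(m+3)^d(m+5)^d\big)\le1-pL^d. \]

Fix a site $v$ and explore backwards from time $0$. Let $\cT_0$ consist of the tile containing $v$. Let $\cT_{j+1}$ be the union of the sets $\cT(Q)$, $Q\in\cT_j$, formed from the step that ends at time $-j$. The noise of that step is independent of $\cT_j$, so
\begin{equation}\label{eq:die}
\Pr(\cT_j\ne\emptyset)\le\E|\cT_j|\le(1-pL^d)^j.
\end{equation}
When $\cT_j=\emptyset$, the value at $v$ at time $0$ does not depend on the state at time $-j$. Since a Gibbs measure exists and every Gibbs measure is stationary, it follows that there is exactly one, and that the PCA converges to it from every initial state. By~\eqref{eq:die}, the PCA is exponentially uniformly ergodic.

\subsection{Spatial mixing}
Let $\Delta\subset\Lambda$ be finite and put $j:=\lfloor\dist(\Delta,\Lambda^c)/((m+5)L)\rfloor$. Run two copies of the chain with suppressed firings from time $-j$, using the same noise and starting from $\mu_\Lambda^\tau$ and $\mu_\Lambda^{\tau'}$. At time $0$ they still have these laws. For $v\in\Delta$ and $i<j$, every block meeting a tile of $\cT_i$ lies at distance less than $(i+1)(m+5)L$ from $v$ in its entirety, and so is contained in $\Lambda$. Hence the suppression does not affect the first $j$ steps of the exploration from $v$, and the two copies agree at $v$ whenever $\cT_j=\emptyset$. By~\eqref{eq:die} and a union bound,
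\[ \|\mu_\Lambda^\tau-\mu_\Lambda^{\tau'}\|_\Delta\le|\Delta|\,(1-pL^d)^j, \]
which gives~\eqref{eq:wsm}. \qed

\section{Open questions}\label{sec:open}

The exponent $d-1$ enters our proof as the dimension of a separating surface. It cannot be replaced by $0$ in general: the critical planar Ising model has polynomially decaying correlations, and it has a coding with power-law tails by the results of~\cite{S2}.

\begin{question}
What is the smallest $a_d$ such that tails $O(r^{-a})$ with $a>a_d$ force exponential weak spatial mixing for every fillable interaction on $\Z^d$?
\end{question}

Without an assumption on the tails, the obstruction of~\cite{BS} excludes only translation-invariant Gibbs measures.

\begin{question}
Suppose that an interaction with positive weights has an ffiid Gibbs measure. Must this be its only Gibbs measure?
\end{question}

Finally, uniqueness can fail under general hard constraints, but the gap in the tails might survive.

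\begin{question}
Is every Markov random field which is ffiid with finite expected coding volume also ffiid with exponential tails?
\end{question}

\begin{thebibliography}{99}

\bibitem{Alexander} K.~S. Alexander, \emph{On weak mixing in lattice models}, Probab. Theory Related Fields \textbf{110} (1998), 441--471.

\bibitem{Berg} J.~van den Berg, \emph{A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet}, Comm. Math. Phys. \textbf{152} (1993), 161--166.

\bibitem{BS} J.~van den Berg and J.~E. Steif, \emph{On the existence and nonexistence of finitary codings for a class of random fields}, Ann. Probab. \textbf{27} (1999), 1501--1522.

\bibitem{CGT} J.-R. Chazottes, S.~Gallo and D.~Y. Takahashi, \emph{Finitary coding and Gaussian concentration for random fields}, arXiv:2602.14618.

\bibitem{DS} R.~L. Dobrushin and S.~B. Shlosman, \emph{Constructive criterion for the uniqueness of Gibbs field}, in Statistical Physics and Dynamical Systems, Birkh\"auser, 1985, 347--370.

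\bibitem{HS} O.~H\"aggstr\"om and J.~E. Steif, \emph{Propp--Wilson algorithms and finitary codings for high noise Markov random fields}, Combin. Probab. Comput. \textbf{9} (2000), 425--439.

\bibitem{HaS} M.~Harel and Y.~Spinka, \emph{Finitary codings for the random-cluster model and other infinite-range monotone models}, Electron. J. Probab. \textbf{27} (2022).

\bibitem{Hastings} M.~B. Hastings, \emph{Classifying quantum phases with the Kirby torus trick}, Phys. Rev. B \textbf{88} (2013), 165114.

\bibitem{MP} B.~Marcus and R.~Pavlov, \emph{An integral representation for topological pressure in terms of conditional probabilities}, Israel J. Math. \textbf{207} (2015), 395--433.

\bibitem{MOS} F.~Martinelli, E.~Olivieri and R.~H. Schonmann, \emph{For 2-D lattice spin systems weak mixing implies strong mixing}, Comm. Math. Phys. \textbf{165} (1994), 33--47.

\bibitem{MaS} K.~Marton and P.~C. Shields, \emph{The positive-divergence and blowing-up properties}, Israel J. Math. \textbf{86} (1994), 331--348.

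\bibitem{MS} T.~Meyerovitch and Y.~Spinka, \emph{Entropy-efficient finitary codings}, arXiv:2201.06542.

\bibitem{PW} J.~G. Propp and D.~B. Wilson, \emph{Exact sampling with coupled Markov chains and applications to statistical mechanics}, Random Structures Algorithms \textbf{9} (1996), 223--252.

\bibitem{Simon} B.~Simon, \emph{Correlation inequalities and the decay of correlations in ferromagnets}, Comm. Math. Phys. \textbf{77} (1980), 111--126.

\bibitem{S1} Y.~Spinka, \emph{Finitary coding for the sub-critical Ising model with finite expected coding volume}, Electron. J. Probab. \textbf{25} (2020), no.~8, 1--27.

\bibitem{S2} Y.~Spinka, \emph{Finitary codings for spatial mixing Markov random fields}, Ann. Probab. \textbf{48} (2020), 1557--1591.

\end{thebibliography}

\end{document}
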